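\documentclass[runningheads,12pt]{llncs}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[in]{fullpage}

\def\calS{\mathcal{S}}
\def\calT{\mathcal{T}}
\def\opt{\mathrm{opt}}
\def\gap{\mathrm{gap}}
\def\tO{\widetilde{O}}

\begin{document}

\title{Faster $k$ Shortest Simple Paths\\ in Weighted Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle
\pagestyle{plain}

\begin{abstract}
Given a directed graph with $n$ vertices, $m$ edges and nonnegative real weights, we study two problems on the simple paths between two given vertices: (1) the top-$k$ problem: find the $k$ shortest paths, and (2) the threshold problem: find all paths of length at most $\theta$. Since Yen's algorithm of 1971, the worst-case price of each reported path has been $\Theta(n)$ single-source shortest path computations, or one all-pairs computation. We lower this price by a polynomial factor. We find $k$ paths deterministically in $O((n\sqrt{k}+kn^{2/3})(m+n\log n))$ time. For dense graphs we give a second algorithm, which takes $\tO(n^3k^{1/3}+kn^{7/3})$ time for the threshold problem, and also for the top-$k$ problem when the weights are polynomially bounded integers.
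\end{abstract}

\section{Introduction}
\label{sec:intro}

In routing, network design and the analysis of biological networks, one shortest path is often not enough. The user may need alternatives, or may have constraints that the weights do not express. A common remedy is to list many short paths and choose among them afterwards; see Eppstein's survey \cite{EppSurvey}. Paths that repeat a vertex are usually useless for this purpose, and the problem of listing only simple paths goes back to 1963 \cite{CKR}.

Let $G=(V,E)$ be a directed graph with $n$ vertices and $m$ edges, without loops or parallel edges. Every edge has a nonnegative real weight, and the {\em length} $w(Q)$ of a walk $Q$ is its total weight. Let $s\neq t$ be two vertices such that $t$ is reachable from $s$. We call a simple path from $s$ to $t$ a {\em solution}. The two problems are as follows.

\begin{description}
\item[Top-$k$ problem:] Given $k\geq 1$, report $k$ shortest solutions, with ties broken arbitrarily (or all solutions, if there are fewer than $k$).
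\item[Threshold problem:] Given $\theta$, report all solutions of length at most $\theta$. For this problem, $k$ denotes one plus the number of reported solutions.
\end{description}

We write $D=m+n\log n$, so that Dijkstra's algorithm takes $O(D)$ time \cite{FT}. The notation $\tO(\cdot)$ hides factors polylogarithmic in $n$.

\subsection{Previous Work}

Yen \cite{Yen} and Lawler \cite{Lawler} solved the top-$k$ problem with $O(kn)$ single-source computations, which is $O(knD)$ time. Gotthilf and Lewenstein \cite{GL} used $O(k)$ all-pairs shortest path (APSP) computations instead and obtained $O(k(mn+n^2\log\log n))$ time. Any faster APSP algorithm, such as \cite{Wil}, can be substituted in their reduction. The algorithms in \cite{HMS,KM} are often much faster than Yen's in practice, but not in the worst case. For the threshold problem, Rizzi {\em et al.} \cite{RSS} gave an algorithm that also spends $O(nD)$ time per path.

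Better bounds are known for variants. If vertices may repeat, $O(D+k)$ time suffices \cite{EppPaths}. For undirected graphs the bound is $O(kD)$ \cite{KIM}. For unweighted directed graphs, Roditty and Zwick \cite{RZ} gave a randomized $\tO(km\sqrt n)$ time algorithm, and fast matrix multiplication helps for small integer weights \cite{VW,WY}. A $(1+\varepsilon)$-approximation can also be found much faster \cite{Ber}.

In weighted directed graphs, already the case $k=2$ is equivalent to APSP under subcubic reductions \cite{VWW}, and in sparse graphs it is at least as hard as finding a minimum weight cycle \cite{AR18}. These results account for {\em one} computation of APSP type. They leave open whether such a computation is needed for {\em every} path. To our knowledge, no earlier exact algorithm for general weights avoids this.

\subsection{Our Results}

We show that it is not needed. Table~\ref{tab:results} lists our bounds, all of which are deterministic.

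\begin{table}[t]
\centering
{\footnotesize
\begin{tabular}{l@{\quad}l@{\quad}l}
\toprule
 & Top-$k$ problem & Threshold problem\\
\midrule
Previous work & $O(knD)$ \cite{Yen}, or $O(k)$ APSP calls \cite{GL} & $O(knD)$ \cite{RSS}\\
\addlinespace
General case & $O((n\sqrt k+kn^{2/3})D)$ & $O((n\sqrt k+kn^{2/3})D)$\\
\addlinespace
Dense case & $\tO((n^3k^{1/3}+kn^{7/3})\log (nW))^*$ & $\tO(n^3k^{1/3}+kn^{7/3})$\\
\bottomrule
\end{tabular}}
\medskip
\caption{\footnotesize Running times, where $D=m+n\log n$. The bound marked with * is for integer weights in $[0,W]$. The others are for nonnegative real weights.}
\label{tab:results}
\end{table}

\begin{itemize}
\item In the general case, we improve Yen's bound by a factor of $\min\{\sqrt k,n^{1/3}\}$ at every density. For $k\geq n^{2/3}$, the time per path drops from $O(nD)$ to $O(n^{2/3}D)$.
\item In the dense case, we improve Yen's $O(kn^3)$ bound by a factor of $\min\{k,n\}^{2/3}$, up to logarithmic factors. For $k\geq n$, the time per path is $\tO(n^{7/3})$.
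\end{itemize}

The outer loop of our first algorithm is in the spirit of the top-$k$ selection scheme of Li and Wang \cite{LW} for range queries on uncertain data. There, a heap chooses among many ordered sources, and the sources are read in batches so that an expensive search is paid for once per batch. The process overshoots, but only by a bounded amount, and the answer is selected from the resulting superset. In our setting the sources are the prefixes of the paths found so far, and the expensive search is an all-pairs computation.

The obstacle is that different prefixes forbid different vertices, so each seems to need its own search. We show that it is enough to forbid the vertices at which the known paths branch. The resulting values can be wrong, but their running minima along every path are right (Lemma~\ref{lem:scan}). This lets many paths share one search.

Several other ingredients are borrowed. Lemma~\ref{lem:first} follows Demetrescu {\em et al.} \cite{DTCR}. Agarwal and Ramachandran \cite{AR16} used this tool to find two shortest simple paths for all pairs of vertices in $O(nD)$ time. Their observation that a first edge shared by the best paths can be ignored is the closest precedent we know for our treatment of non-branching vertices. Detours through a given vertex (Lemma~\ref{lem:test}) are computed as in \cite{RZ}. We count rounds as in the analysis of parallel best-first search \cite{KZ}. Running Dijkstra's algorithm on a small complete graph for each failed edge, as we do in Lemma~\ref{lem:oracle}, appears in \cite{WY}.

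Section~\ref{sec:pre} contains notation and three simple tools. Sections~\ref{sec:general} and~\ref{sec:dense} treat the general case and the dense case, and Section~\ref{sec:con} lists what remains open.

\section{Preliminaries}
\label{sec:pre}

For a simple path $N$, let $N[a,b]$ be its subpath from $a$ to $b$. We write $+$ for concatenation. A {\em prefix} is an initial subpath of a solution. The prefixes form a tree $\calT$ in which the children of $P$ are the prefixes $P+e$ with $e\in E$. The root is the one-vertex path $s$, the leaves are the solutions, and every node has depth less than $n$. We use ``node'' for $\calT$ and ``vertex'' for $G$. A node counts as its own ancestor.

For a node $P$, let $v(P)$ be its last vertex, and let $\opt(P)$ be the minimum length of a solution that extends $P$. We may assume $k\leq n^n$, so an operation on a heap with $O(kn)$ items takes $O(D)$ time.

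\begin{lemma}\label{lem:probe}
Given a node $P$, in $O(D)$ time we can compute $\opt(P')$ for all children $P'$ of $P$. A solution attaining any one of these values can then be reported in $O(n)$ time.
\end{lemma}
\begin{proof}
Delete the vertices of $P$, compute a tree of shortest paths into $t$, and examine the edges that leave $v(P)$ in $G$.\qed
\end{proof}

We call this a {\em probe} of $P$. Yen's algorithm probes every prefix of every reported solution. The next lemma describes what happens if we search from $v(P)$ without deleting all of $P$.

\begin{lemma}\label{lem:short}
Let $P$ be a node that is not a leaf, and let $Q$ be a walk from $v(P)$ to $t$. Let $f$ be the last edge of $Q$ whose tail is on $P$, and let $A$ be the ancestor of $P$ that ends at this tail. Then $A+f$ is a child of $A$, it is not an ancestor of $P$, and $\opt(A+f)\leq w(P)+w(Q)$.
\end{lemma}
\begin{proof}
Since $t$ is not on $P$, the part of $Q$ after $f$, including the head of $f$, avoids $P$. Remove the cycles from this part and append it to $A+f$. The result is a solution. Its length is at most $w(P)+w(Q)$ because the weights are nonnegative.\qed
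\end{proof}

For an edge $e$ leaving a vertex $v$, a {\em $(v,e)$-walk} is a walk that starts at $v$ with an edge other than $e$ and never returns to $v$.

\begin{lemma}\label{lem:first}
Given a subgraph of $G$ and a vertex $v$, after $O(D)$ preprocessing time we can return in $O(1)$ time the length of a shortest $(v,e)$-walk to $b$ in the subgraph, for any $e$ and any $b\neq v$.
\end{lemma}
\begin{proof}
Delete the edges into $v$, compute a shortest path tree from $v$, and discard the unreachable vertices (for which the answer is $\infty$). Let $d(y)$ be the distance to $y$, and for $y\neq v$ let $f(y)$ be the first edge of the tree path to $y$. If $e\neq f(b)$, the answer is $d(b)$. It remains to compute, for all $b$, the minimum length $d'(b)$ of a walk to $b$ that does not start with $f(b)$.

Call an edge $(u,y)$ an {\em entry} if $u=v$ and $(u,y)\neq f(y)$, or if $u\neq v$ and $f(u)\neq f(y)$. A walk to $b$ that does not start with $f(b)$ contains an entry, and all vertices $y$ after its last entry have $f(y)=f(b)$. Conversely, take the tree path to $u$, an entry $(u,y)$, and then a walk from $y$ to $b$ along which $f$ is constant. This does not start with $f(b)$. Hence one more run of Dijkstra's algorithm computes $d'$. It uses only the edges whose two ends have the same $f$-value, and the initial label of $y$ is the minimum of $d(u)+w(u,y)$ over all entries $(u,y)$.\qed
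\end{proof}

\section{The General Case}
\label{sec:general}

Most of this section concerns the top-$k$ problem. We use the parameters
$$q=\left\lfloor\min\{\sqrt k,\,n^{1/3}\}\right\rfloor,\qquad h=\lceil n/q\rceil,\qquad B=\lceil k/q\rceil,\qquad K=2q^2 .$$
The algorithm runs in $2q$ rounds, and each round finds up to $B$ solutions. Nodes at most $h$ levels below a known branching point are probed one by one. The other nodes are examined together once per round, with one all-pairs computation for about $K$ solutions.

\subsection{The Explored Tree}
\label{sec:explored}

We maintain a set $\calS$ of solutions, which initially consists of one shortest solution. A node is {\em explored} if it is a prefix of a member of $\calS$. The explored nodes are stored explicitly as a tree. For an explored node $P$, define
$$\gap(P)=\min\{\opt(P') : P' \text{ is an unexplored child of } P\},$$
where $\min\emptyset=\infty$. To {\em expand} a node $P$ with finite gap, we add to $\calS$ a solution of length $\gap(P)$ that extends an unexplored child of $P$. This takes one probe, and it is the only way in which $\calS$ changes. It does not decrease $\gap(P)$, and it leaves the gaps of the other previously explored nodes unchanged.

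The {\em owner} of an explored node $P$ is the earliest member of $\calS$ that extends $P$. Each added solution is optimal for the first new node on it, and hence for all new nodes on it. Therefore, the owner of $P$ has length $\opt(P)$.

The {\em key nodes} are the root, the members of $\calS$, and the nodes with at least two explored children. All other explored nodes are {\em inner nodes}. An inner node has exactly one explored child, which lies on its owner. A key node never becomes inner again.

A {\em detour} of a solution $N$ is a simple path $J$ from a vertex $v$ of $N$ to a later vertex $b$ of $N$, such that $J$ has no interior vertex on $N$ and is not an edge of $N$. Its {\em value} is the length of the solution $N[s,v]+J+N[b,t]$.

\begin{lemma}\label{lem:detour}
If $P$ is an inner node with owner $N$, then $\gap(P)$ is the minimum value of a detour of $N$ that starts at $v(P)$.
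\end{lemma}
\begin{proof}
Each such detour gives a solution through an unexplored child of $P$. Conversely, let $Z$ be a solution through an unexplored child of $P$. Let $b$ be the first vertex of $Z$ after $v=v(P)$ that lies on $N$. Since $Z$ is simple, $b$ comes after $v$ on $N$, and $Z[v,b]$ is a detour. The walk $N[v,b]+Z[b,t]$ never returns to $P$, so Lemma~\ref{lem:short} gives
$$w(N)=\opt(P)\leq w(N[s,b])+w(Z[b,t]).$$
Thus $w(N[b,t])\leq w(Z[b,t])$, and the detour has value at most $w(Z)$.\qed
\end{proof}

A detour $J$ from $v$ to $b$ {\em meets} a vertex $x$ if $x$ is an interior vertex of $J$ or of $N[v,b]$. All detours that meet a fixed vertex can be handled together.

\begin{lemma}\label{lem:test}
Given a solution $N$ and a vertex $x$, in $O(D)$ time we can compute a number $\tau_x(v)$ for every vertex $v$ of $N$ such that (1) $\tau_x(v)$ is at most the value of every detour from $v$ that meets $x$, and (2) if $\tau_x(v)<\infty$, then some detour from $v$ has value at most $\tau_x(v)$.
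\end{lemma}
\begin{proof}
We distinguish whether $x$ is on $N$.

If $x$ is not on $N$, let $\alpha(v)$ be the distance from $v$ to $x$ and $\beta(b)$ the distance from $x$ to $b$, both over paths with no interior vertex on $N$. Two runs of Dijkstra's algorithm give these for all $v$ and $b$ on $N$. One backward sweep of $N$ then gives
$$\tau_x(v)=w(N[s,v])+\alpha(v)+\min_{b\text{ after }v}\{\beta(b)+w(N[b,t])\}.$$
Property (1) is immediate. For (2), remove the cycles from the walk from $v$ through $x$ to the minimizing vertex $b$. Its ends occur only once, so the resulting path still has an interior vertex, and it is a detour.

If $x$ is on $N$ and $v$ is before $x$, let $\tau_x(v)$ be the minimum value of a detour from $v$ to a vertex after $x$. For all other $v$, let $\tau_x(v)=\infty$. To compute these values, run Dijkstra's algorithm backwards from the vertices $b$ after $x$, with initial labels $w(N[b,t])$, passing only through vertices that are not on $N$.\qed
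\end{proof}

We call this a {\em test} of $N$ at $x$. Each inner node $P$ stores the minimum $\tau(P)$ of $\tau_x(v(P))$ over all tests performed so far on its owner (initially $\infty$). By Lemmas~\ref{lem:detour} and~\ref{lem:test}, we always have $\tau(P)\geq\gap(P)$.

\subsection{The Blocks}
\label{sec:blocks}

The {\em skeleton} is the tree on the key nodes obtained by suppressing the inner nodes. It has $O(|\calS|)$ edges. The inner nodes on a skeleton edge have the same owner as its lower end, and we call this solution the owner of the edge.

We maintain an Euler tour of the skeleton. It is a sequence of {\em steps} that traverses each edge once downwards and once upwards. The tour is divided into contiguous {\em blocks} of at most $2K$ steps. The ends of the steps of a block $\Gamma$ form a connected subtree of the skeleton. Let $P_\Gamma$ be the highest node of this subtree. Let $X_\Gamma\subseteq V$ consist of $t$ and the last vertices of the nodes of this subtree, so that $|X_\Gamma|=O(K)$. We keep the following invariant.

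\begin{description}
\item[Block invariant:] For every block $\Gamma$, the owner of each edge with a step in $\Gamma$ has been tested at every vertex of $X_\Gamma$.
\end{description}

\begin{lemma}\label{lem:blocks}
We can maintain the block invariant in $O(KD)$ time per expansion, with $O(1+|\calS|/K)$ blocks.
\end{lemma}
\begin{proof}
Initially there is one block with two steps, and two tests suffice. Suppose we expand $P$. If $P$ was inner, its skeleton edge is subdivided into two edges with the same owner. We replace each of the two steps of the old edge by two steps in the same block. In either case, a new edge joins $P$ to the new solution. We insert its two steps at a place where the tour visits $P$, and put them in the block of a neighboring step.

At most two blocks change. Each gains at most four steps, and its set $X_\Gamma$ gains at most one vertex. Hence $O(K)$ tests restore the invariant. If a block now has more than $2K$ steps, we cut it in half, which preserves the invariant. Each half has between $K$ and $K+2\leq 2K$ steps, and the bound on the number of blocks follows.\qed
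\end{proof}

\subsection{Computing the Records}
\label{sec:records}

An inner node is a {\em record} if its gap is finite and strictly smaller than the gap of every proper ancestor that is inner. We cannot afford to compute all gaps, but we can find the records. To this end we compute an estimate $\lambda(P)$ for every inner node $P$.

Let $\Gamma$ be the block that contains the downward step of the skeleton edge of $P$. Let $Y_\Gamma$ be the union of $X_\Gamma$ and the vertex set of the path $P_\Gamma$. Let $N$ be the owner of $P$, let $v=v(P)$, and let $e$ be the edge of $N$ that leaves $v$. Let $b$ be the first vertex of $N$ after $v$ that belongs to $X_\Gamma$; it exists because $t\in X_\Gamma$. Let $G(\Gamma,v)$ be the graph $G$ without the edges that leave the vertices of $Y_\Gamma\setminus\{v\}$. If $\delta$ denotes the length of a shortest $(v,e)$-walk to $b$ in $G(\Gamma,v)$, then we set
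$$\lambda(P)=\min\{\,\tau(P),\ w(P)+\delta+w(N[b,t])\,\}.$$
Note that the graph $G(\Gamma,v)$ depends on $P$ only through $\Gamma$ and $v$.

\begin{lemma}\label{lem:scan}
For every inner node $P$, we have (1) $\lambda(P)\leq\gap(P)$, and (2) $\gap(A)\leq\lambda(P)$ for some inner ancestor $A$ of $P$.
\end{lemma}
\begin{proof}
We first prove (1), assuming $\gap(P)<\infty$. By Lemma~\ref{lem:detour}, $N$ has a detour $J$ of value $\gap(P)$ from $v$ to some vertex $b'$. If $J$ meets a vertex of $X_\Gamma$, then $\tau(P)\leq\gap(P)$ by the block invariant and Lemma~\ref{lem:test}.

Suppose $J$ meets no vertex of $X_\Gamma$. Then $b$ is not an interior vertex of $N[v,b']$, so $b'$ is not after $b$ on $N$. Thus $J+N[b',b]$ is a $(v,e)$-walk to $b$. Its interior vertices avoid $X_\Gamma$, by the assumption on $J$ and the choice of $b$. They also avoid $P$, and hence its prefix $P_\Gamma$. The walk therefore lies in $G(\Gamma,v)$, and
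$$w(P)+\delta+w(N[b,t])\leq w(P)+w(J)+w(N[b',t])=\gap(P).$$

Next we prove (2). If $\lambda(P)=\tau(P)$, we take $A=P$. Otherwise, let $Q'$ be a shortest $(v,e)$-walk to $b$ in $G(\Gamma,v)$, and apply Lemma~\ref{lem:short} to $Q=Q'+N[b,t]$. We obtain an ancestor $A$ of $P$ and an edge $f$ with $\opt(A+f)\leq\lambda(P)$. Since $N[b,t]$ is disjoint from $P$, the edge $f$ belongs to $Q'$. It suffices to show that $A$ is inner and $A+f$ is unexplored. There are two cases.

\begin{enumerate}
\item $A=P$. Since $Q'$ never returns to $v$, the edge $f$ is its first edge. Hence $f\neq e$, and $P+f$ is unexplored.
\item $A\neq P$. The edge $f$ of $G(\Gamma,v)$ leaves $v(A)\neq v$, so $v(A)\notin Y_\Gamma$. As $v(A)$ is not on $P_\Gamma$, the node $A$ lies strictly between $P_\Gamma$ and $P$. The subtree of $\Gamma$ is connected, and it contains $P_\Gamma$ and the upper end of the skeleton edge of $P$. It thus contains every key node between $P_\Gamma$ and $P$. Since $v(A)\notin X_\Gamma$, the node $A$ is inner. Its only explored child is an ancestor of $P$, while $A+f$ is not. Hence $A+f$ is unexplored.\qed
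\end{enumerate}
\end{proof}

\begin{lemma}\label{lem:records}
All records and their gaps can be computed in $O((1+|\calS|/K)\,nD)$ time.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:scan} to all inner ancestors of a node. It shows that the minimum of $\lambda$ over these ancestors equals the minimum of $\gap$ over them. Consequently, $P$ is a record if and only if $\lambda(P)$ is finite and strictly smaller than $\lambda(A)$ for all proper inner ancestors $A$, and in this case $\gap(P)=\lambda(P)$. Given $\lambda$, one traversal of the explored tree finds the records.

To compute $\lambda$, we first sweep the owner of each skeleton edge in $O(n)$ time. This gives $b$, $w(P)$ and $w(N[b,t])$ for all inner nodes $P$ on the edge. We group the inner nodes of each block by their last vertex. For each block $\Gamma$ and each vertex $v$, we apply Lemma~\ref{lem:first} once to $G(\Gamma,v)$, after which each value $\delta$ takes $O(1)$ time. By Lemma~\ref{lem:blocks}, the total time is $O((1+|\calS|/K)nD+n|\calS|)$. The last term is absorbed because $K=O(n)$.\qed
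\end{proof}

\subsection{The Top-$k$ Problem}
\label{sec:topk}

Some explored nodes are {\em open}, and an open node stays open. A min-heap $H$ holds the open nodes that have a finite gap, with their current gaps as keys. Opening a node takes one probe and at most one heap insertion. We keep a second invariant.

\begin{description}
\item[Window invariant:] Every key node is open, and so is every explored node at most $h$ levels below a key node.
\end{description}

Initially this requires opening $O(h)$ nodes. When a node $P$ is expanded, the only nodes that can violate the invariant are the new leaf, the first $h$ new nodes below $P$, and, if $P$ was inner, the first $h$ nodes below $P$ on its old skeleton edge. We open them, and we update the key of $P$ by another probe. This takes $O(hD)$ time per expansion.

Each of the $2q$ rounds consists of two steps.

\begin{enumerate}
\item Compute the records by Lemma~\ref{lem:records}. Among the records that are not open, select $B$ with the smallest gaps (or all, if there are fewer) and open them.
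\item Repeat the following $B$ times, stopping early if $H$ is empty: expand a node of minimum key in $H$, and restore the two invariants.
\end{enumerate}

After the last round, we sort $\calS$ by length and report its first $k$ members (or all of $\calS$, if $|\calS|<k$).

The solutions need not enter $\calS$ in order of length, since a node with a small gap may stay outside $H$ for many rounds. The following lemma shows that this does no harm.

\begin{lemma}\label{lem:correct}
If a solution $Z$ is not in $\calS$ after the last round, then $\calS$ contains at least $k$ solutions of length at most $w(Z)$.
\end{lemma}
\begin{proof}
Call an explored node {\em unfinished} if its gap is at most $w(Z)$. Call a round {\em full} if it adds $B$ solutions of length at most $w(Z)$. Since $qB\geq k$, it is enough to show that at most $q$ of the $2q$ rounds are not full.

At all times, the longest explored prefix of $Z$ is unfinished. Let $\varphi$ be the minimum depth of an unfinished prefix of $Z$, so that $0\leq\varphi<n$. Gaps never decrease, and a newly explored prefix of $Z$ is deeper than all previously explored ones. Hence $\varphi$ never decreases. We claim that every round that is not full increases $\varphi$ by more than $h$. As $qh\geq n$, this proves the lemma.

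Consider such a round, and let $P$ be the prefix of $Z$ of depth $\varphi$ when the round begins. We first show that $P$ is open after Step~1. If $P$ is a key node, this follows from the window invariant. Otherwise $P$ is a record, because it is unfinished and none of its proper ancestors is. If $P$ were not open after Step~1, then this step would have opened $B$ other nodes with gaps at most $\gap(P)\leq w(Z)$. An expansion affects only one of the nodes already in $H$. Each of the $B$ iterations of Step~2 would then find a key of at most $w(Z)$, and the round would be full. So $P$ is open.

Since the round is not full, some iteration of Step~2 begins with $H$ empty or with its minimum key above $w(Z)$. At this moment, no open node is unfinished. In particular, the gap of $P$ has increased, so $P$ has been expanded and is a key node. By the window invariant, all explored nodes at most $h$ levels below $P$ are open, and hence none of them is unfinished. Therefore $\varphi$ now exceeds the depth of $P$ by more than $h$.\qed
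\end{proof}

By Lemma~\ref{lem:correct}, either $\calS$ contains all solutions, or it has at least $k$ members and no solution outside $\calS$ is shorter than a reported one. The output is thus correct, also in the presence of ties.

\begin{lemma}\label{lem:time}
The algorithm runs in $O(knD/q)$ time.
\end{lemma}
\begin{proof}
There are at most $2qB=O(k)$ expansions, so $|\calS|=O(k)$. The time is spent as follows.
\begin{enumerate}
\item The expansions and the window invariant take $O(khD)=O(knD/q)$ time.
\item The block invariant takes $O(kKD)=O(kq^2D)$ time, which is $O(knD/q)$ since $q^3\leq n$.
\item Computing the records $2q$ times, each time followed by linear-time selection, takes $O(q(1+k/q^2)nD)$ time, which is $O(knD/q)$ since $q^2\leq k$.
\item Opening the selected records and sorting $\calS$ take $O(kD)$ time.\qed
\end{enumerate}
\end{proof}

Substituting the value of $q$ gives our main result.

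\begin{theorem}\label{theo:topk}
In a directed graph with nonnegative real weights, the $k$ shortest simple paths from $s$ to $t$ can be found deterministically in $O((n\sqrt k+kn^{2/3})(m+n\log n))$ time.
\end{theorem}

\subsection{The Threshold Problem}

We apply Theorem~\ref{theo:topk} to find $1,2,4,\ldots$ shortest solutions. We stop when a solution longer than $\theta$ appears or when fewer solutions are returned than were requested. The running times form a geometric series, and the last request is for $O(k)$ solutions.

\begin{theorem}\label{theo:threshold}
For nonnegative real weights, the threshold problem can be solved deterministically in $O((n\sqrt k+kn^{2/3})(m+n\log n))$ time.
\end{theorem}

\section{The Dense Case}
\label{sec:dense}

Here we again forbid only the vertices at which the solutions branch. A depth-first traversal of the output then changes the forbidden set only $O(k)$ times, although it may visit $\Theta(kn)$ nodes. This makes a dynamic data structure affordable.

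We use the following result of Demetrescu and Italiano \cite{DI}. Consider a directed graph on $\nu$ vertices with nonnegative real weights, initially without edges. An {\em update} changes the edges incident to one vertex arbitrarily. Then $r$ updates can be processed deterministically in $O((r+\nu)\nu^2\log^3\nu)$ total time, such that any current distance can be read in $O(1)$ time.

\subsection{The Threshold Problem}

We first suppose that both $\theta$ and a bound $k$ are given, and that we may stop after reporting $k$ solutions. Call a node $P$ {\em feasible} if $\opt(P)\leq\theta$, and call it a {\em fork} if it has at least two feasible children. Let $X(P)$ be the set of the last vertices of the forks that are proper ancestors of $P$.

\begin{lemma}\label{lem:fork}
Let $P+e$ be a feasible child of $P$, and let $\delta$ be the length of a shortest $(v(P),e)$-walk to $t$ in $G-X(P)$. Then $P$ is a fork if and only if $w(P)+\delta\leq\theta$.
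\end{lemma}
\begin{proof}
If $P$ is a fork, take a solution of length at most $\theta$ through another child of $P$. Its part from $v(P)$ to $t$ is a $(v(P),e)$-walk that avoids $X(P)$, so $w(P)+\delta\leq\theta$.

Conversely, suppose $w(P)+\delta\leq\theta$, and apply Lemma~\ref{lem:short} to a walk $Q$ attaining $\delta$. We obtain a feasible node $A+f$ that is not an ancestor of $P$. If $A\neq P$, then the child of $A$ towards $P$ is also feasible, so $A$ is a fork and $v(A)\in X(P)$. This is impossible because $v(A)$ is on $Q$. Hence $A=P$, the edge $f$ is the first edge of $Q$, and $P+f$ is a second feasible child of $P$.\qed
\end{proof}

The next lemma computes $\delta$ faster than a probe does.

\begin{lemma}\label{lem:oracle}
For any integer $g$ with $1\leq g\leq n$, we can maintain an initially empty set $X\subseteq V\setminus\{t\}$ under $r$ insertions and deletions in $\tO(g(n+r)n^2)$ total time, and support the following query in $\tO((n/g)^2)$ time: given a vertex $v\notin X\cup\{t\}$ and an edge $e$ leaving $v$, return the length of a shortest $(v,e)$-walk to $t$ in $G-X$.
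\end{lemma}
\begin{proof}
Give the vertices distinct labels of $\ell=\lceil\log_2 n\rceil$ bits. Partition $V\setminus\{t\}$ into at most $g$ classes of at most $\lceil n/g\rceil$ vertices. For each class $F$, form a graph $G_F$ from $G$ by replacing every $u\in F$ with $2\ell+1$ copies. One copy is a {\em sink}, which receives the incoming edges of $u$ and has no outgoing edges. The others are {\em sources} $u_{i,c}$, for $1\leq i\leq\ell$ and $c\in\{0,1\}$. The source $u_{i,c}$ has no incoming edges, and it has those outgoing edges of $u$ whose heads have $i$-th bit equal to $c$. We regard $t$ as its own sink.

For each $F$, we maintain the structure of \cite{DI} on $G_F$ without the edges incident to the vertices of $X$ or their copies. The graph $G_F$ has $O(n\log n)$ vertices, and a change of $X$ causes $O(\log n)$ updates in it. Including the initial construction, this gives the stated total time.

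For a query, let $F$ be the class of $v$. We build a graph on $(F\cup\{t\})\setminus X$ with an edge $(u,z)$ for all $u\neq t$ and $z\neq v$. If $u\neq v$, the weight of $(u,z)$ is the minimum distance from a source of $u$ to the sink of $z$. This is the minimum length of a nonempty walk from $u$ to $z$ in $G-X$ with no interior vertex in $F$. If $u=v$, we use only the $\ell$ sources of $v$ that do not have the edge $e$. Every other edge leaving $v$ has a head whose label differs from that of the head of $e$, so it belongs to one of these sources.

Cutting a $(v,e)$-walk at its visits to $F$ shows that the distance from $v$ to $t$ in the small graph is at most the required length. Conversely, every path from $v$ to $t$ in the small graph expands to a $(v,e)$-walk in $G-X$ of the same length. Building the graph and running Dijkstra's algorithm take $O(|F|^2\log n)$ time.\qed
\end{proof}

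We now traverse the feasible nodes in depth-first order. On arriving at a node $P$, we know a solution $N$ of length at most $\theta$ that extends $P$, and the structure of Lemma~\ref{lem:oracle} holds $X=X(P)$. At the root, $N$ is a shortest solution; if it is longer than $\theta$, there is nothing to report.

If $P$ is a leaf, we report it. Otherwise, let $e$ be the next edge of $N$. By Lemma~\ref{lem:fork}, one query decides whether $P$ is a fork. If it is not, we move to $P+e$ and keep $N$. If it is, we probe $P$ to obtain its feasible children and a solution for each. We then insert $v(P)$ into $X$, visit these children recursively, and delete $v(P)$ from $X$.

Until $k$ solutions have been reported, at most $kn$ nodes are visited. Fewer than $k+n$ of them are forks, because a visited fork either is an ancestor of the last reported solution or has reported solutions below two of its children. The total time is therefore
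$$\tO\big(g(n+k)n^2+kn(n/g)^2\big).$$
With $g=\lceil\min\{k,n\}^{1/3}\rceil$, this is $\tO(n^3k^{1/3}+kn^{7/3})$. When no bound $k$ is given, we try $k=1,2,4,\ldots$ until the traversal finishes.

\begin{theorem}\label{theo:densethreshold}
For nonnegative real weights, the threshold problem can be solved deterministically in $\tO(n^3k^{1/3}+kn^{7/3})$ time.
\end{theorem}

\subsection{The Top-$k$ Problem}

Assume that the weights are integers in $[0,W]$, where $W\geq1$. The above traversal decides whether at least $k$ solutions have length at most $\theta$. If this fails for $\theta=nW$, the traversal has reported all solutions. Otherwise, binary search finds the least integer $\theta$ for which it holds. We report all solutions of length at most $\theta-1$, of which there are $k'<k$. The traversal for $\theta$ returns $k$ solutions, and at least $k-k'$ of them have length exactly $\theta$. We report $k-k'$ of those.

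\begin{theorem}\label{theo:densetopk}
For integer weights in $[0,W]$, the $k$ shortest simple paths from $s$ to $t$ can be found deterministically in $\tO((n^3k^{1/3}+kn^{7/3})\log(nW))$ time.
\end{theorem}

\section{Conclusions}
\label{sec:con}

We have shown that the $k$ shortest simple paths of a weighted directed graph can be found with polynomially fewer than $kn$ single-source computations whenever $k\geq n^{\varepsilon}$ for a constant $\varepsilon>0$. Our bounds concern total time rather than the delay between outputs, they give no gain for constant $k$, and we do not claim that the exponents are optimal. The main remaining question is whether $\tO(mn+km)$ time is possible. It is also open whether Theorem~\ref{theo:densetopk} extends to real weights, and whether the same sharing of searches can speed up the ranking of perfect matchings.

\end{document}
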